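\documentclass[runningheads]{llncs}
\usepackage{amsmath,amssymb,booktabs}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\Arr}{\mathit{Arr}}
\newcommand{\LD}{\mathit{LD}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\alg}[1]{\textsf{#1}}

\title{Time-Dependent Distance Oracles for Asymmetric and Non-Concave Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Oracles for Asymmetric and Non-Concave Networks}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
We give $(1+\eps)$-approximate distance oracles for sparse directed networks with continuous, piecewise linear, FIFO arc-travel-times. The oracle of Kontogiannis and Zaroliagis assumes bounded slopes and bounded opposite trips. Its space is about $(1+K^*)n^{2-\alpha}$, where $K^*$ counts the concavity-spoiling breakpoints and $\alpha$ tends to zero with $\eps$. Assuming only bounded slopes, we obtain space $\tO((n+K^*)n^{1-c})$ and query time $\tO(n^{1-c})$ for an absolute constant $c>0$. We also obtain any query time $\tO(n^\delta)$ with space $\tO((1+K^*)n^{2-\delta^2/30})$. With neither assumption, we obtain subquadratic space and sublinear query time whenever the number of such breakpoints, counted cyclically, is $n^{1-\Omega(1)}$. The preprocessing time is polynomial, but not subquadratic.
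\end{abstract}

\section{Introduction}

A distance oracle stores enough about a graph to estimate any distance quickly, without tabulating all pairs. It is judged by its space, its query time and its \emph{stretch}, the worst ratio of a reported distance to the true one. For sparse static undirected graphs, stretch $1+\eps$ is possible with subquadratic space and sublinear query time \cite{AG,Aga,BCC,KR}. In these constructions the saving in the exponent of the space vanishes as $\eps\to0$.

\subsection{Problem setting and motivation}

In a \emph{time-dependent} network, the time needed to cross an arc is a periodic function of the moment at which the arc is entered. A query $(o,d,t)$ asks for the shortest travel time from $o$ to $d$ when leaving at time $t$. We work under the usual FIFO property: entering an arc later never means leaving it earlier. A time-dependent version of Dijkstra's algorithm, \alg{TDD}, then answers a query in near-linear time \cite{Dre}.

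Two features of road traffic make oracles difficult. Congestion can make a trip far slower in one direction than in the other. Also, a delay function with a morning peak and an evening peak is not concave. If a constant fraction of the arcs behave in this way, the number $K^*$ of breakpoints at which a slope increases is $\Omega(n)$.

\subsection{Related work and main challenge}

Foschini, Hershberger and Suri \cite{FHS} showed that one exact travel-time function can have $n^{\Theta(\log n)}$ breakpoints, and that approximate ones are much smaller. Kontogiannis and Zaroliagis \cite{KZ} built the first oracle with provable guarantees. They assume that shortest-travel-time functions have \emph{bounded slopes}, and that \emph{opposite trips} take the same time up to a constant factor. With recursion budget $r$, their oracle has space and preprocessing time about $(1+K^*)n^{2-\alpha}$, and query time about $n^{(r+1)\alpha}$. Their stretch bound is at least $1+\psi/(r+1)$, where $\psi\ge2$ depends on the two assumptions. Stretch $1+\eps$ with query time $n^\delta$ therefore forces $\alpha\le\delta\eps/\psi$, and the space bound is subquadratic only for $K^*<n^\alpha$.

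Kontogiannis, Wagner and Zaroliagis \cite{KWZ} removed the dependence on $K^*$. They keep both assumptions and add two more, which restrict the growth of Dijkstra balls and tie the Dijkstra rank to the travel time. They use the same recursive query, so their exponents still depend on the stretch. Later work engineered these oracles for road networks \cite{KPP}.

The challenge is thus to handle many non-concave arcs without assumptions on growth or symmetry, and with exponents that do not deteriorate as $\eps\to0$.

\subsection{Our contribution}

Table~\ref{tab:results} lists our bounds. There $K^\circ$ is the cyclic version of $K^*$, which also counts a slope increase at the point where two periods meet. We improve the main theorem of \cite{KZ} in three ways.

\begin{itemize}
\item[(i)] Opposite trips may be arbitrary, and no exponent depends on $\eps$ or on the slope bound.
\item[(ii)] A concavity-spoiling breakpoint costs $n^{1-c}$ words instead of $n^{2-\alpha}$. In particular, every network with bounded slopes and $K^*=O(n)$ has an oracle with truly subquadratic space and truly sublinear query time.
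\item[(iii)] For $K^\circ\le n^{1-\Omega(1)}$, the same conclusion holds with no assumption at all.
\end{itemize}

\begin{table}[t]
\centering\small
\begin{tabular}{@{}lllll@{}}
\toprule
 & Assumptions & Space & Query & Preproc.\ time\\
\midrule
\cite{KZ} & slopes, trips & $(1+K^*)n^{2-\alpha}$ & $n^\delta$ & $(1+K^*)n^{2-\alpha}$\\
\cite{KWZ} & these, two more & $n^{2-\beta}$ & $n^\delta$ & $n^{2-\beta}$\\
\midrule
Cor.~\ref{cor:main}(a) & slopes & $(1+K^*)n^{2-\gamma}$ & $n^\delta$ & $(1+K^*)n^{2+\delta}$\\
Cor.~\ref{cor:main}(b) & slopes & $(n+K^*)n^{1-c}$ & $n^{1-c}$ & $(n+K^*)n^{1+2\delta}$\\
Thm.~\ref{thm:free}(a) & none & $n^{2-\gamma}+K^\circ n$ & $n^\delta+K^\circ$ & $n^{2+\delta}+K^\circ n$\\
Thm.~\ref{thm:free}(b) & none & $(1+K^\circ)n^{2-\gamma}$ & $n^\delta$ & $(1+K^\circ)n^{2+\delta}$\\
\bottomrule
\end{tabular}
\smallskip
\caption{Oracles of stretch $1+\eps$, ignoring lower-order factors. The exponents $\alpha$ and $\beta$ vanish with $\eps$. The exponents $\gamma=\delta^2/30$ and $c$ depend only on $\delta$.}
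\label{tab:results}
\end{table}

We do not match the subquadratic preprocessing \emph{time} of \cite{KZ,KWZ}. At our level of generality this would refute the directed $k$-cycle hypothesis. Indeed, a static digraph has zero slopes and $K^*=0$, and under that hypothesis no finite approximation of $n$ prescribed distances in a sparse digraph takes truly subquadratic time \cite{DJVW}. Our oracles also return travel times only, not paths.

Several ingredients are known. Pruning a search by lower bounds from landmarks comes from \cite{GH}, and from \cite{NDSL} in the time-dependent case. Bounding search regions by random sampling and double counting follows \cite{TZ}. Sampling departure times under a slope bound appears in \cite{KWZ}. Rounding delays geometrically and shifting a trip onto a breakpoint follow \cite{FHS}. Halving the time axis is standard for offline dynamic graphs \cite{Epp,LS}. The case of constant delays contains the reachability problem of P\u{a}tra\c{s}cu \cite{Pat}, for which such a trade-off was conjectured to be impossible \cite{GKLP}. We prove the required search procedure in full, directly in continuous time; our contribution is the time-dependent theorems.

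Section~\ref{sec:prelim} gives the ingredients and an overview. Sections~\ref{sec:summaries} and~\ref{sec:deadline} treat a short interval of departure times. Section~\ref{sec:hub} treats the whole period, and Section~\ref{sec:free} treats unbounded slopes. Section~\ref{sec:main} collects the main results, and Section~\ref{sec:concl} concludes.

\section{Ingredients and Overview of Our Approach}
\label{sec:prelim}

\subsection{Notation}

The network $G=(V,A)$ has $n$ vertices and $O(n)$ arcs. Each arc $a$ has a continuous, piecewise linear, positive delay function $D[a]$ of period $T$. Its arrival function $\Arr[a](t)=t+D[a](t)$ is non-decreasing. A \emph{journey} is a path together with a departure time. We write $\Arr[o,d](t)$ for the earliest arrival at $d$ from $(o,t)$, and
\[
D[o,d](t)=\Arr[o,d](t)-t,\qquad \LD[o,d](x)=\max\{t:\Arr[o,d](t)\le x\}
\]
for the shortest travel time and the latest departure. These are $\infty$ and $-\infty$, respectively, if $d$ is unreachable. In queries we may assume $o\ne d$ and $t\in[0,T)$.

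The delay functions have $K$ breakpoints in total. Of these, $K^*$ lie in $(0,T)$ and increase the slope. The number $K^\circ$ also counts slope increases at time $0$. Every non-constant arc contributes at least one to $K^\circ$.

Let $D_{\min}$ and $D_{\max}$ be the extreme arc delays, and let $\Phi=\max\{T,D_{\max}\}/D_{\min}$. We use the real RAM and take $0<\eps\le1$. The notation $\tO$ hides a polynomial of absolute degree in $1/\eps$, in $\log(nK\Phi)$, and in the slope bound when one is assumed. Constant factors may depend on the constants $\delta,\delta'$. We omit the cost of reading and storing the input.

\subsection{Facts of the FIFO property}

Each function $\Arr[u,v]$ is non-decreasing, and
\begin{equation}\label{eq:triangle}
\Arr[u,w](t)\le \Arr[v,w](\Arr[u,v](t)).
\end{equation}
\alg{TDD} computes $\Arr[o,\cdot](t)$ in time $\tO(n)$. Its reverse version computes, in the same time, the latest departures that meet at least one of a given set of deadlines at vertices.

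We fix how \alg{TDD} breaks ties. A \emph{label} is a pair (time, number of arcs), ordered lexicographically. The origin has label $(t,0)$. A vertex $u$ settled with label $(\tau,j)$ offers $(\Arr[uv](\tau),j+1)$ to each out-neighbour $v$. A vertex keeps its smallest offer, and its parent is the vertex of least index making that offer.

An offer exceeds the label that produced it, even on an arc of zero delay. So vertices are settled in non-decreasing order of label, and the final label of $v\neq o$ is the smallest offer from all its in-neighbours. For $\sigma=(o,t)$, we call these labels and parents \emph{canonical}. We write $P(\sigma,v)$ for the tree path to $v$, and $\tau(\sigma,v)=\Arr[o,v](t)$.

\subsection{Towards an oracle for asymmetric networks}

We use only the upper half of the first assumption of \cite{KZ}, with $\mu=1+\Lambda_{\max}$ in their notation. It is dropped in Section~\ref{sec:free}.

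\medskip\noindent
\textbf{Assumption S (Bounded Slopes).} \emph{There is $\mu\ge1$ such that, for all $o,d$ and all $t\le t'$, we have $\Arr[o,d](t')\le \Arr[o,d](t)+\mu(t'-t)$.}
\medskip

A static graph satisfies this with $\mu=1$.

We need a more general kind of destination. A \emph{target} $F$ is a set of vertices $f$ with offsets $w_f\ge0$. Define
\[
\Arr[v,F](t)=\min_{f\in F}\{\Arr[v,f](t)+w_f\},\qquad D[v,F](t)=\Arr[v,F](t)-t.
\]
Monotonicity, inequality~\eqref{eq:triangle} and Assumption~S all hold with $F$ as the final destination.

\subsection{Overview of our approach}

The oracle of \cite{KZ} routes a trip through a landmark, and uses the opposite trip to pay for the detour. We use landmarks to discard vertices instead. Suppose that a traveller leaving a landmark misses a deadline, yet reaches $v$ no later than we do. Then we cannot meet that deadline through $v$. The difficulty is to find such a landmark quickly. We find it using the path by which the search reached $v$. This gives a table that is shared by all targets, and a summary of sublinear size for each target.

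One table serves only a short interval of departure times. To cover the period, we round the delays and group together intervals in which few arcs change. A trip that avoids the changing arcs is a path in a static graph. Any other trip passes through a \emph{hub} attached to a changing arc. There are only $\tO(K^*)$ hubs, and each is stored as two targets, in sublinear space.

\section{Preprocessing Deadline Summaries}
\label{sec:summaries}

In this section and the next, the network is either $G$ or a static graph with $O(n)$ arcs, and it satisfies Assumption~S. Replace every vertex by a directed cycle of zero-delay arcs, with one copy of the vertex for each incident arc. All copies of a vertex are equivalent, so travel times and Assumption~S are preserved. There are still $O(n)$ vertices. We may therefore assume that all in-degrees and out-degrees are at most $2$.

Fix a grid of times $x_i=x_0+ig$, for $0\le i\le m$ with $m\ge1$. A \emph{start} is a pair $\sigma=(o,x_i)$; there are $X=n(m+1)$ starts. For a real $q\ge1$ and an integer $L\ge1$, put
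\[
h=\lceil4q\ln X\rceil,\qquad B=X^{1/L},\qquad k=hq+m+1,\qquad M=qh^Lk.
\]
Each vertex becomes a \emph{landmark} independently with probability $1/q$. A fixed set of $h$ vertices contains no landmark with probability at most $X^{-4}$.

\subsection{The Shared Table}

The table stores $\Arr[\ell,v](x_i)$ for every landmark $\ell$, vertex $v$ and grid time $x_i$. It also stores, for every vertex $v$, a \emph{class tree}, which does not depend on the landmarks.

The root class consists of the starts $\sigma$ for which $P(\sigma,v)$ exists and has at most $h$ vertices. A class $C$ with $|C|\le k$ is a leaf. A larger class is \emph{split} as follows. A vertex is \emph{heavy} for $C$ if it lies on more than $\max\{k,|C|/B\}$ of the paths $P(\sigma,v)$ with $\sigma\in C$. Note that $v$ is heavy. The \emph{gate} of $\sigma$ in $C$ is the last non-heavy vertex of $P(\sigma,v)$, or its first vertex if all are heavy. The children of $C$ group its starts by gate.

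For each split class we store its heavy vertices, its gates, and pointers to those children that are split. We do not store the members of any class. Given the path $P(\sigma,v)$, this information lets us walk down through all split classes containing $\sigma$.

\begin{lemma}[Size of the Table]\label{lem:table}
Split classes have depth less than $L$, and each has at most $3hB$ gates. The table has expected size $O(LnX/q)$ and can be built in time $\tO(LhnX)$.
\end{lemma}
\begin{proof}
A child with a non-heavy gate has size at most $\max\{k,|C|/B\}$, because the gate lies on all its paths. In a child with a heavy gate, all starts have the same origin, so its size is at most $m+1\le k$. Hence classes of depth $L$ have size at most $k$.

A split class has at most $h\min\{B,|C|/k\}$ heavy vertices. Every gate is heavy or is an in-neighbour of a heavy vertex, which gives the bound on gates. The classes at one depth are disjoint, so a class tree takes $O(LhX/k)=O(LX/q)$ words. The landmark data have expected size $nX/q$. To build the table, run \alg{TDD} from every start, and then scan at most $X$ paths of $h$ vertices for each depth of each tree.
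\qed\end{proof}

\subsection{The Summary of a Target}

Fix a target $F$ and a deadline $\theta<x_m$. A start $(o,x_i)$ is \emph{timely} if $\Arr[o,F](x_i)\le\theta$, and \emph{late} if $\Arr[o,F](x_i)>\theta+\mu g$.

For every vertex $u$, let $x^*(u)$ be the first grid time $x$ with $\Arr[u,F](x)>\theta$. It exists because $x_m>\theta$. Put
\[
\kappa(u,v)=\Arr[u,v](x^*(u)).
\]
The \emph{summary} of $(F,\theta)$ consists of $F$, the times $x^*(\ell)$ for all landmarks $\ell$, and a list of exceptional starts defined in the next section. Thus $\kappa(\ell,v)$ can be looked up whenever $\ell$ is a landmark.

\begin{lemma}[Witnesses]\label{lem:witness}
(a) If $\kappa(u,v)\le\tau<\infty$, then $\Arr[v,F](\tau)>\theta$.
(b) If $\sigma$ is late and $u$ lies on $P(\sigma,v)$, then $\kappa(u,v)\le\tau(\sigma,v)$.
\end{lemma}
\begin{proof}
For (a), $\Arr[v,F](\tau)\ge \Arr[v,F](\kappa(u,v))\ge \Arr[u,F](x^*(u))>\theta$.

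For (b), let $\tau=\tau(\sigma,u)$. By~\eqref{eq:triangle}, $\Arr[u,F](\tau)>\theta+\mu g$. Let $x$ be the last grid time not after $\tau$. Either $x=x_m>\theta$, or $\tau-x<g$ and Assumption~S applies. In both cases $\Arr[u,F](x)>\theta$. So $x^*(u)\le\tau$, and $\kappa(u,v)\le \Arr[u,v](\tau)\le\tau(\sigma,v)$.
\qed\end{proof}

\section{Deadline Query Algorithm}
\label{sec:deadline}

The algorithm \alg{DQA} distinguishes timely starts from late ones. Given $\sigma$, it runs \alg{TDD} from $\sigma$ and keeps a set $W$ of landmarks, initially empty. When a vertex $v$ is extracted from the queue with time $\tau$, it does the following.

\begin{enumerate}
\item If $v\in F$ and $\tau+w_v\le\theta$, return \emph{yes}.
\item If some $\ell\in W$ has $\kappa(\ell,v)\le\tau$, discard $v$.
\item Otherwise inspect $v$ itself. If the search path to $v$ has at most $h$ vertices, also inspect all gates of all split classes containing $\sigma$ in the class tree of $v$. If an inspected vertex is a landmark $\ell$ with $\kappa(\ell,v)\le\tau$, add one such landmark to $W$ and discard $v$.
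\item If $v$ was not discarded, \emph{expand} it by relaxing its outgoing arcs. Abort if more than $M$ vertices have now been expanded.
\end{enumerate}

If the queue becomes empty, return \emph{no}. The \emph{exceptional} starts are the late starts on which the search aborts; they are found during preprocessing. After an abort, return \emph{no} if $\sigma$ is exceptional and \emph{yes} otherwise.

\subsection{Correctness of \alg{DQA}}

Discarding a vertex might cause its descendants to be reached along other paths, which the class trees do not describe. The set $W$ removes such descendants, so that Step~3 is well defined.

\begin{lemma}\label{lem:canonical}
If the canonical parent of $z$ is expanded, then $z$ receives its canonical label and parent before it is extracted. If $v$ reaches Step~3, then it has its canonical label, its search path is $P(\sigma,v)$, and all earlier vertices of this path have been expanded.
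\end{lemma}
\begin{proof}
We use induction on the extractions. All vertices expanded so far have canonical labels, so every offer made to a vertex is at least its canonical label. The canonical parent of $z$ has a smaller label than any such offer. If this parent is expanded, it is therefore expanded before $z$ is extracted, and it supplies the winning offer. This proves the first statement.

Now let $v$ be extracted with time $\tau$. Let $z$ be the first vertex of $P(\sigma,v)$ that has not been expanded. It has its canonical label and parent. If $z=v$, we are done. Otherwise its label is smaller than that of $v$, so it was already extracted and discarded. Hence some $\ell\in W$ has $\kappa(\ell,z)\le\tau(\sigma,z)$. By~\eqref{eq:triangle},
\[
\kappa(\ell,v)\le \Arr[z,v](\tau(\sigma,z))\le\tau(\sigma,v)\le\tau .
\]
Thus $v$ does not get past Step~2.
\qed\end{proof}

\begin{lemma}\label{lem:dqa}
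For every choice of landmarks, \alg{DQA} returns yes on timely starts and no on late starts.
\end{lemma}
\begin{proof}
For a late start, Step~1 never succeeds, since it would exhibit a timely journey. The queue empties, or the search aborts and the start is exceptional. Either way the answer is no.

For a timely start, let $f$ attain the minimum in the definition of its arrival at $F$. Every vertex $z$ of $P(\sigma,f)$ satisfies $\Arr[z,F](\tau(\sigma,z))\le\theta$. By Lemmata~\ref{lem:canonical} and~\ref{lem:witness}(a), applied successively along this path, none of these vertices is discarded. So Step~1 succeeds or the search aborts. Either way the answer is yes.
\qed\end{proof}

\subsection{Complexity of \alg{DQA}}

\begin{lemma}\label{lem:exceptions}
The expected size of a summary is $O(|F|+n/q+L)$. \alg{DQA} runs in time $\tO(M(M+LhB))$.
\end{lemma}
\begin{proof}
For each split class in the tree of $v$, order its gates $u$ by $\kappa(u,v)$, breaking ties by index. These orders do not depend on the landmarks. With probability at least $1-(L+1)X^{-2}$, both of the following hold:
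\begin{itemize}
\item every canonical path with at least $h$ vertices contains a landmark;
\item every split class with at least $h$ gates has a landmark among its first $h$ gates.
\end{itemize}
Indeed, there are at most $nX$ paths and $nLX$ split classes. Assume that both statements hold, and suppose that a late start $\sigma$ expands $v$.

By Lemma~\ref{lem:canonical}, every vertex $u$ of $P(\sigma,v)$ is expanded. Lemma~\ref{lem:witness}(b) gives $\kappa(u,u)\le\tau(\sigma,u)$, so none of them is a landmark. The path thus has fewer than $h$ vertices, and $\sigma$ belongs to the root class of $v$.

Let $C$ be a split class containing $\sigma$, and let $u$ be the gate of $\sigma$ in $C$. Since $v$ survived Step~3, every landmark $\ell$ that is a gate of $C$ satisfies
\[
\kappa(\ell,v)>\tau(\sigma,v)\ge\kappa(u,v).
\]
So $u$ is among the first $h$ gates of $C$. This holds at every depth. Hence the late starts that expand $v$ lie in at most $h^L$ leaves, and there are at most $h^Lk$ of them.

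Summing over $v$, all late starts together make at most $nh^Lk$ expansions. At most $n/q$ of them can make more than $M$. The failure event adds at most $(L+1)/X$ to the expected number of exceptional starts. The size bound follows.

Finally, there are $O(M)$ extractions. Each inspects $O(M)$ members of $W$ and $O(LhB)$ path vertices and gates.
\qed\end{proof}

Trying all deadlines on the grid turns these decisions into estimates.

\begin{theorem}\label{thm:estimate}
Let $\delta\in(0,1]$ be a constant and $\gamma=\delta^2/30$. Let $\Delta>0$ and $0<\eta\le1$, with $1/\eta=\tO(1)$. For the departure interval $[x_0,x_0+\Delta]$ there is a table of expected size $\tO(n^{2-\gamma})$, and for each target $F$ a summary of expected size $\tO(|F|+n^{1-\gamma})$, with the following property. Given $o$ and a time $t$ in the interval, one can compute in time $\tO(n^\delta)$ an estimate $E$ such that
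\[
E\ge D[o,F](t)\ \text{ always},\qquad E\le D[o,F](t)+\eta\Delta\ \text{ if }D[o,F](t)\le3\Delta.
\]
The table is built in time $\tO(n^{2+\delta})$, and a summary in time $\tO(n^{1+\delta})$.
\end{theorem}
\begin{proof}
Take $g=\eta\Delta/(3\mu)$, $m=\lceil6\Delta/g\rceil$, $q=n^\gamma$ and $L=\lceil3/\delta\rceil$. Store a summary of $(F,\theta)$ for each grid time $\theta<x_m$. Round $t$ up to a grid time $x$, and run \alg{DQA} on $(o,x)$ for each deadline. If $\theta$ is the first deadline answered yes, return $E=\theta+\mu g-t$. If there is none, return $\infty$.

A yes means that the start is not late, so $\Arr[o,F](t)\le\theta+\mu g$. Conversely, $\Arr[o,F](x)\le \Arr[o,F](t)+\mu g$. If $D[o,F](t)\le3\Delta$, the first grid time at or after $\Arr[o,F](x)$ is less than $x_m$, and is answered yes. The error is then at most $(2\mu+1)g\le\eta\Delta$.

The size bounds follow from Lemmata~\ref{lem:table} and~\ref{lem:exceptions}, since $m=\tO(1)$. As $L\le4/\delta$, we have $(2L+6)\gamma<\delta/2$. Therefore
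\[
M(M+LhB)\le m^2\,q^{2L+6}\,n^{1/L}(\log X)^{O(L)}=\tO(n^\delta),
\]
where the spare factor $n^{\delta/6}$, together with one more factor $m$, absorbs the logarithms. To build the summary of $(F,\theta)$, two reverse runs of \alg{TDD} determine the times $x^*$ and the late starts. We then run the search from each late start.
\qed\end{proof}

For a static graph we use Theorem~\ref{thm:estimate} with $t=x_0=0$. Applied to the reversed graph, it estimates distances \emph{from} a target.

\section{$(1+\eps)$-approximate Query Algorithm}
\label{sec:hub}

Throughout this section $G$ satisfies Assumption~S, and $\eta=\eps/(20\mu^2)$.

\subsection{Subdividing the Time Axis}
\label{sec:time}

Call an arc \emph{marked} if its delay is not concave on $[0,T]$. A marked arc with $j$ slope increases is monotone on each of at most $2(j+1)$ subintervals of $[0,T]$. Divide each of them into $\tO(1)$ closed intervals on which the delay varies by a factor of at most $1+\eta$. The endpoints, including $0$ and repeated with period $T$, are the \emph{events} of the arc. There are $\tO(K^*)$ events per period.

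All unmarked arcs share one subdivision. Let $s=\min\{D_{\min},T/2\}$. The \emph{cuts} are $0$, $T/2$, and the points $y$ and $T-y$ for $y=s(1+\eta)^i<T/2$, $i\ge0$, repeated with period $T$. There are $\tO(1)$ cuts per period. If $\varphi$ is positive and concave on $[0,T]$, then $\varphi(y)/y$ is non-increasing and $\varphi(y)/(T-y)$ is non-decreasing. So $\varphi$ varies by a factor of at most $1+\eta$ between consecutive cuts. The only possible exceptions are the intervals next to multiples of $T$, which have length at most $D_{\min}$.

A \emph{piece} of an arc is an interval between consecutive events if the arc is marked, and between consecutive cuts otherwise.

A \emph{scale} is a number $\Delta=2^jT$, with $j\in\mathbb Z$, in $[D_{\min},2nD_{\max}]$. There are $\tO(1)$ scales, and every finite travel time lies in $(\Delta/2,\Delta]$ for one of them. We build a separate structure for each scale.

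Fix $\Delta$. Form a binary tree by halving $[0,T)$ until the intervals have length at most $\Delta$. Its leaves are called \emph{windows}. For a node $J=[t_s,t_f)$ we define:
\begin{itemize}
\item its \emph{span}, the interval $[t_s,t_f+2\Delta]$;
\item its \emph{load}, which is $\infty$ if the span contains a cut, and otherwise the number of events of all arcs in the span;
\item the set $U(J)$ of endpoints of the arcs that have an event in the span;
\item if the load is finite, the static graph $G_J$ of all arcs with no event in the span. The length of an arc is its maximum delay on the piece containing the span. Distances in $G_J$ are written $\dist_J$.
\end{itemize}
We store only the root and the children of nodes with positive load.

If $\Delta\ge T$, the tree is a single node. Otherwise all spans lie in $[0,3T]$, there are $\tO(1)$ levels, and a point lies in at most four spans per level. It follows that
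\begin{equation}\label{eq:count}
\#\{J:\mathrm{load}(J)>b\}=\tO(1+K^*/b),\qquad
\sum_{\mathrm{load}(J)<\infty}\mathrm{load}(J)=\tO(K^*).
\end{equation}

\begin{lemma}\label{lem:static}
Let $J$ have finite load.
\begin{itemize}
\item[(a)] If $J'\subseteq J$, then $U(J')\subseteq U(J)$, and $G_J$ is a subgraph of $G_{J'}$ with the same lengths. Every arc with an endpoint outside $U(J)$ belongs to $G_J$.
\item[(b)] If $[t,t+\dist_J(u,v)]$ lies in the span, then $D[u,v](t)\le\dist_J(u,v)$.
\item[(c)] A journey within the span that uses only arcs of $G_J$ has length at most $1+\eta$ times its duration.
\end{itemize}
\end{lemma}
\begin{proof}
Part (a) holds because the spans are nested. For (b), follow a shortest path of $G_J$. By induction, each arc is entered within the span, so its delay is at most its length. For (c), note that the span is longer than $D_{\min}$. It therefore lies in a piece on which the delay varies by a factor of at most $1+\eta$.
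\qed\end{proof}

\subsection{Hubs and the Algorithm \alg{HUB}}

Fix constants $0<\delta'\le\delta\le1$. Put $\gamma=\delta^2/30$, $\gamma'=\delta'^2/30$ and $b^+=n^{1-\gamma'/2}$, and choose $1\le b\le b^+$. We apply Theorem~\ref{thm:estimate}, always with the current $\Delta$ and $\eta$, to three kinds of nodes.

\begin{itemize}
\item A \emph{busy window} is a window of load greater than $b$. We store a table for $G$ on this window, and summaries for all single destinations, with parameter $\delta$.
\item A \emph{batch} is a maximal node $J$ of load at most $b$. We store a table for $G_J$, and summaries for all single destinations, with parameter $\delta$.
\item A \emph{block} is a maximal node $I$ of load at most $b^+$. We store tables for $G_I$ and its reverse, with parameter $\delta'$.
\end{itemize}

A \emph{hub} in block $I$ is given by offsets $w_f^-,w_f^+\in[0,\infty]$ for $f\in U(I)$. It defines
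\[
y^-(v)=\min_{f\in U(I)}\{\dist_I(v,f)+w_f^-\},\qquad
y^+(v)=\min_{f\in U(I)}\{w_f^++\dist_I(f,v)\}.
\]
After omitting infinite offsets, these are distances to and from targets of size at most $2b^+$. We store their two summaries, and denote the resulting estimates by $\hat y^-$ and $\hat y^+$. Each hub belongs to a node $J$, and uses the block containing $J$. There are two kinds.

\begin{itemize}
\item A \emph{static hub} $(J,z)$ has $J$ strictly below a batch, and $z\in U(\mathrm{parent}(J))$. Its offsets are $w_f^-=\dist_J(f,z)$ and $w_f^+=\dist_J(z,f)$.
\item A \emph{timed hub} $(J,z,x)$ has $J$ a non-busy window, $z\in U(J)$, and $x$ a multiple of $\eta\Delta$ in the span of $J$. Its offsets are $w_f^-=x-\LD[f,z](x)$ and $w_f^+=D[z,f](x)$.
\end{itemize}

For a static hub we have
\begin{equation}\label{eq:hub}
y^-(v)=\dist_J(v,z),\qquad y^+(v)=\dist_J(z,v).
\end{equation}
The left sides cannot be smaller, since $G_I$ is a subgraph of $G_J$. For equality, split a shortest path of $G_J$ at its first, respectively last, vertex in $U(I)$, and use Lemma~\ref{lem:static}(a).

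Given $(o,d,t)$, the algorithm \alg{HUB} does the following for each scale. It walks from the root towards the window containing $t$, and stops at that window or at the first node of load zero. If it ends at a busy window, that window's estimate of $D[o,d](t)$ is the only candidate. Otherwise let $J_0\supset\dots\supset J_r$ be the part of the walk that starts at a batch. The candidates are:
\begin{enumerate}
\item the estimate of $\dist_{J_0}(o,d)$;
\item $\hat y^-(o)+\hat y^+(d)$, for each static hub of $J_1,\dots,J_r$;
\item $x-t+\hat y^+(d)$, for each timed hub $(J_r,z,x)$ with $t+\hat y^-(o)\le x$.
\end{enumerate}
Candidates exceeding $2\Delta$ are rejected. The answer is the least remaining candidate over all scales, or $\infty$ if none remains.

\subsection{Correctness and Quality of \alg{HUB}}

\begin{lemma}\label{lem:stretch}
The answer lies between $D[o,d](t)$ and $(1+\eps)D[o,d](t)$.
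\end{lemma}
\begin{proof}
\emph{No underestimate.} For a busy window this is Theorem~\ref{thm:estimate}. By~\eqref{eq:hub}, a candidate of type 1 or 2 is at least $\dist_J(o,d)$ for some node $J\ni t$. If it is at most $2\Delta$, Lemma~\ref{lem:static}(b) applies.

For an accepted candidate of type 3, we have $t\le x\le x+y^+(d)\le t+2\Delta$. All these times lie in the span of the block $I$. Since $y^-(o)\le x-t$, some $f$ satisfies $t+\dist_I(o,f)\le \LD[f,z](x)$. By Lemma~\ref{lem:static}(b), we can reach $f$ by that time, and hence $z$ by time $x$. The same lemma shows that from $(z,x)$ we can reach $d$ by time $x+y^+(d)$.

\smallskip\noindent
\emph{Stretch.} Let $P$ be an optimal journey, of duration $D\in(\Delta/2,\Delta]$. We find a candidate at scale $\Delta$ of value at most $D+7\mu^2\eta\Delta$. This value is at most $(1+\eps)D\le2\Delta$, so the candidate is accepted.

A busy window gives $D+\eta\Delta$. If $P$ lies in $G_{J_0}$, then type 1 gives $D+2\eta\Delta$, by Lemma~\ref{lem:static}(c). If $P$ lies in $G_{J_i}$ but not in $G_{J_{i-1}}$, then it visits some $z\in U(J_{i-1})$. By~\eqref{eq:hub}, the hub $(J_i,z)$ gives $D+3\eta\Delta$.

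In the remaining case, $P$ does not lie in $G_{J_r}$. Then $J_r$ has positive load, so it is a window, and $P$ visits some $z\in U(J_r)$. Let $\tau=\Arr[o,z](t)$, and let $x$ be the first multiple of $\eta\Delta$ at or after $\tau+3\mu\eta\Delta$. Put $t'=t+3\eta\Delta$. Assumption~S gives
\[
\Arr[o,z](t')\le x,\qquad \Arr[z,d](x)\le t+D+4\mu^2\eta\Delta\le t+2\Delta.
\]
In particular, $(J_r,z,x)$ is a timed hub.

Let $f$ be the first vertex of $U(I)$ on an optimal journey from $(o,t')$ to $z$, and let $\tau_f$ be the time at which it is reached. Then $\tau_f\le \LD[f,z](x)$, and the prefix up to $f$ lies in $G_I$. By Lemma~\ref{lem:static}(c),
\[
y^-(o)\le(1+\eta)(\tau_f-t')+x-\tau_f\le x-t'+2\eta\Delta=x-t-\eta\Delta.
\]
Thus $\hat y^-(o)\le x-t$, and the hub passes its test.

Likewise, split an optimal journey from $(z,x)$ to $d$ at its last vertex in $U(I)$. The suffix lies in $G_I$, so $y^+(d)\le(1+\eta)D[z,d](x)\le D[z,d](x)+2\eta\Delta$. The candidate is therefore at most $\Arr[z,d](x)-t+3\eta\Delta\le D+7\mu^2\eta\Delta$.
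\qed\end{proof}

\subsection{Complexity of \alg{HUB}}

\begin{lemma}\label{lem:cost}
The expected space is $\tO\big((1+K^*/b)n^{2-\gamma}+n^{2-\gamma'}+K^*n^{1-\gamma'/2}\big)$. The preprocessing time is $\tO((1+K^*/b)n^{2+\delta})$, and the query time is $\tO(n^\delta+bn^{\delta'})$.
\end{lemma}
\begin{proof}
The root has infinite load, so every batch has a parent of load greater than $b$. By~\eqref{eq:count}, there are $\tO(1+K^*/b)$ busy windows and batches. Each costs $\tO(n^{2-\gamma})$ space and $\tO(n^{2+\delta})$ time.

Similarly, there are $\tO(1+K^*/b^+)$ blocks. Each costs $\tO(n^{2-\gamma'})$ space and $\tO(n^{2+\delta'})$ time.

By the second bound in~\eqref{eq:count}, there are $\tO(K^*)$ hubs. Each costs $\tO(b^++n^{1-\gamma'})$ space. Its offsets come from two runs of \alg{TDD}, and its summaries take $\tO(n^{1+\delta'})$ time. Adding these costs gives the space and preprocessing bounds.

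At each scale, a query makes one estimate with parameter $\delta$. The nodes $J_0,\dots,J_r$ have load at most $b$, so it examines $\tO(b)$ hubs, each in time $\tO(n^{\delta'})$.
\qed\end{proof}

\section{Networks with Unbounded Slopes}
\label{sec:free}

We now drop Assumption~S and put $\eta=\eps/6$. Theorem~\ref{thm:estimate} remains available for static graphs.

Repeat the construction of Section~\ref{sec:time}, but mark every non-constant arc and use no cuts. A constant arc has the single piece $\mathbb R$. There are $\tO(K^\circ)$ events per period, and Lemma~\ref{lem:static} still holds. So does~\eqref{eq:count}, with $K^\circ$ in place of $K^*$, whenever $\Delta<T$. The graph of the root consists of the constant arcs.

Without a slope bound, a small delay can be very costly. We therefore delay a journey only for as long as none of its arcs crosses an event. For each event $e$ of an arc $a$ and each scale $\Delta$, call the times
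\[
e+i\eta\Delta,\qquad i\in\mathbb Z,\quad |i|\le\lceil4/\eta\rceil,
\]
\emph{stops} of $a$. We write a stop as $(z,x)$, where $z$ is the tail of $a$ and $x$ is the time. Stops repeat with period $T$, and there are $\tO(K^\circ)$ per period. Define
\[
S(o,d,t)=\min\{\Arr[z,d](x):(z,x)\text{ is a stop and }\LD[o,z](x)\ge t\}.
\]
By~\eqref{eq:triangle}, $S(o,d,t)\ge \Arr[o,d](t)$.

\begin{lemma}\label{lem:stops}
Let $P$ be an optimal journey for $(o,d,t)$, of duration $D\in(\Delta/2,\Delta]$. Suppose that an arc $a$ of $P$ has an event in the span of the window containing $t$. Then $S(o,d,t)\le t+(1+\eps)D$.
\end{lemma}
\begin{proof}
Let $P$ enter $a$ at time $\tau$. The event is within $3\Delta$ of $\tau$, so $a$ has a stop in $[\tau,\tau+\eta\Delta]$. Keep the path fixed and increase its departure time continuously. Let $t'\ge t$ be the first departure time at which some arc is entered at one of its stops, say $(z,x)$. Such a time exists, because entry times are continuous and unbounded.

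Events are stops, so during this shift every entry time stays within one piece. Each delay on the path therefore changes by a factor of at most $1+\eta$. After the shift, $a$ is entered no later than $\tau+\eta\Delta$, and no earlier than
\[
t'+\frac{\tau-t}{1+\eta}\ge t'+\tau-t-\eta\Delta.
\]
Hence $t'\le t+2\eta\Delta$. The shifted journey shows that $\LD[o,z](x)\ge t'\ge t$, and that
\[
\Arr[z,d](x)\le t'+(1+\eta)D\le t+D+3\eta\Delta\le t+(1+\eps)D.
\]
\qed\end{proof}

\section{Main Results}
\label{sec:main}

In the following statements, the stretch and the query time hold for every query and every outcome of the random choices. Space and preprocessing time are in expectation.

\begin{theorem}\label{thm:main}
Let $G$ be a sparse time-dependent FIFO network satisfying Assumption~S. Fix constants $0<\delta'\le\delta\le1$, and put $\gamma=\delta^2/30$ and $\gamma'=\delta'^2/30$. For every $1\le b\le n^{1-\gamma'/2}$, there is an oracle of stretch $1+\eps$ with
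\begin{itemize}
\item[(i)] space $\tO\big((1+K^*/b)n^{2-\gamma}+n^{2-\gamma'}+K^*n^{1-\gamma'/2}\big)$;
\item[(ii)] preprocessing time $\tO\big((1+K^*/b)n^{2+\delta}\big)$;
\item[(iii)] query time $\tO(n^\delta+bn^{\delta'})$.
\end{itemize}
\end{theorem}
\begin{proof}
Combine Lemmata~\ref{lem:stretch} and~\ref{lem:cost}.
\qed\end{proof}

\begin{corollary}\label{cor:main}
Let $0<\delta\le1/2$. Under Assumption~S there are oracles of stretch $1+\eps$ with:
\begin{itemize}
\item[(a)] space $\tO((1+K^*)n^{2-\delta^2/30})$, query time $\tO(n^\delta)$, and preprocessing time $\tO((1+K^*)n^{2+\delta})$;
\item[(b)] space $\tO((n+K^*)n^{1-c})$, query time $\tO(n^{1-c})$, and preprocessing time $\tO((n+K^*)n^{1+2\delta})$, where $c>0$ depends only on $\delta$.
\end{itemize}
\end{corollary}
\begin{proof}
For (a), take $b=1$ and $\delta'=\delta$. For (b), take $b=n^{1-\gamma/2}$, $\delta'=\gamma/4$ and $c=\gamma'/2$. Then $(K^*/b)n^{2-\gamma}=K^*n^{1-\gamma/2}$ and $bn^{\delta'}=n^{1-\gamma/4}$, while $c\le\gamma/4$.
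\qed\end{proof}

The hidden factors are fixed polynomials. The bounds therefore stay subquadratic and sublinear even when $1/\eps$ and $\mu$ are small powers of $n$, for $K^*=O(n)$ in part (b). The last theorem needs no bound on $\mu$.

\begin{theorem}\label{thm:free}
Let $G$ be any sparse time-dependent FIFO network. Fix a constant $0<\delta\le1$ and put $\gamma=\delta^2/30$. There are oracles of stretch $1+\eps$ with:
\begin{itemize}
\item[(a)] space $\tO(n^{2-\gamma}+K^\circ n)$, query time $\tO(n^\delta+K^\circ)$, and preprocessing time $\tO(n^{2+\delta}+K^\circ n)$;
\item[(b)] space $\tO((1+K^\circ)n^{2-\gamma})$, query time $\tO(n^\delta)$, and preprocessing time $\tO((1+K^\circ)n^{2+\delta})$.
\end{itemize}
\end{theorem}
\begin{proof}
We use the construction of Section~\ref{sec:free}. At each scale, let $J$ be the node at which the walk towards $t$ ends. We will compute an upper estimate of $\dist_J(o,d)$, with error at most $\eta\Delta$ whenever this distance is at most $3\Delta$. Reject it if it exceeds $2\Delta$. Return the minimum of the accepted estimates and $S(o,d,t)-t$.

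By Lemma~\ref{lem:static}(b), this is never an underestimate. Consider an optimal journey, of duration $D\in(\Delta/2,\Delta]$. If it lies in $G_J$, the estimate at scale $\Delta$ is at most $D+2\eta\Delta\le(1+\eps)D$. Otherwise $J$ is a window and Lemma~\ref{lem:stops} applies. It remains to compute the two quantities.

In both variants, store the full vectors $\LD[\cdot,z](x)$ and $\Arr[z,\cdot](x)$ for each stop with $x\in[0,T)$. This takes $\tO(K^\circ n)$ space and time, and periodicity gives the vectors for all other stops. For each origin $o$, list the stops with $\LD[o,z](x)\in[0,2T)$, sorted by this value. The list has length $\tO(K^\circ)$. Among the periodic copies of a stop, the earliest one with $\LD[o,z](x)\ge t$ is best, and it is in the list. So $S(o,d,t)$ is a minimum over a suffix of the list.

For (a), scan this suffix. Apply Theorem~\ref{thm:estimate} to the graph of the root, with all single destinations. For each stored non-root node $J'$ and each $z\in U(\mathrm{parent}(J'))$, store the full vectors $\dist_{J'}(\cdot,z)$ and $\dist_{J'}(z,\cdot)$. By~\eqref{eq:count}, these take $\tO(K^\circ n)$ space and time. A shortest path of $G_J$ either lies in the graph of the root, or first appears in $G_{J'}$ for a non-root node $J'$ of the walk. In the latter case it visits $U(\mathrm{parent}(J'))$. So we take the minimum of the root's estimate and all sums $\dist_{J'}(o,z)+\dist_{J'}(z,d)$ along the walk. There are $\tO(K^\circ)$ such sums, and none is smaller than $\dist_J(o,d)$.

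For (b), apply Theorem~\ref{thm:estimate} to $G_J$, with all single destinations, for each of the $\tO(1+K^\circ)$ nodes at which a walk can end. For each pair $(o,d)$, also store the suffix minimum at every $\lceil n^\delta\rceil$-th position of the list of $o$. This takes $\tO(K^\circ n^{2-\delta})$ space and $\tO(K^\circ n^2)$ time. A query then finds $S(o,d,t)$ by a binary search and a scan of $O(n^\delta)$ entries.
\qed\end{proof}

\section{Conclusions}
\label{sec:concl}

Subquadratic space, sublinear query time and stretch $1+\eps$ require no symmetry in a time-dependent network, and can be achieved with exponents independent of $\eps$. Under bounded slopes this holds with linearly many concavity-spoiling breakpoints. Without any assumption it holds when $K^\circ\le n^{1-\Omega(1)}$.

We have not proved the common generalisation, which would allow both unbounded slopes and $K^\circ=\Theta(n)$. The obstacle for our method is that the test $\LD[o,z](x)\ge t$ in the definition of $S$ must be exact, whereas our summaries need a margin of error.

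Our exponents are small and not optimised. The saving $\delta^2/30$ is guaranteed to exceed that of \cite{KZ} only for $\eps<\delta\psi/30$, and the constant $c$ is much smaller still. It would be interesting to obtain a saving linear in $\delta$, and to report paths as well as travel times.

\end{document}
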